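\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{corollaryA}{Corollary A}
\newtheorem*{corollaryC}{Corollary C}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\emptyset}{\varnothing}

\newcommand{\iso}{\cong}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
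\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fp}{\operatorname{FP}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Cohomological codimension one in arbitrary groups]%
{Near-normal subgroups of\\ cohomological codimension one in arbitrary groups\\ with an application to totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a near-normal subgroup of type $\fp$ in a group $G$, and suppose that $\cd G\le\cd K+1$. We prove that $G$ acts on a tree whose vertex and edge stabilizers are all commensurable with $K$. No finiteness condition is placed on $G$, which may be uncountable, and the coefficients may be any non-zero commutative ring. This extends theorems of Kropholler and Margolis. The proof combines a splitting of Kropholler's spectral sequence with an almost stability theorem for commensurable stabilizers. We also deduce that a totally disconnected locally compact group has rational discrete cohomological dimension at most one if and only if it acts on a tree with compact open stabilizers.
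\end{abstract}

\maketitle

Suppose, to begin with, that $G$ is a group of cohomological dimension $n+1$ with a normal subgroup $K$ of type $\fp$ and dimension $n$. One expects $G/K$ to behave like a one-dimensional group, and the theorems of Stallings \cite{stallings}, Swan \cite{swan} and Dunwoody \cite{dunwoody79} then suggest that it should act on a tree with finite stabilizers. Read in $G$, this says that there is a tree whose vertex and edge stabilizers are all commensurable with $K$. The last statement makes no mention of a quotient group, and it calls only for the following weakening of normality.

\begin{definition}
A subgroup $K$ of $G$ is {\em near-normal}, or {\em commensurated}, if $K\cap gKg^{-1}$ has finite index in both $K$ and $gKg^{-1}$ for every $g\in G$.
\end{definition}

Early results for normal subgroups are due to Bieri \cite{bieri76}. Kropholler treated near-normal subgroups of finitely generated groups, first when $K$ is infinite cyclic \cite{k90} and then when $K$ is a Poincar\'e duality group \cite{k06}. Theorem B of \cite{k06} gives a splitting over a subgroup commensurable with $K$ when $K$ has infinite index, and Theorem C of that paper gives the whole tree provided that the subgroups commensurable with $K$ are small. Walker \cite{walker} dealt with Poincar\'e duality subgroups of non-zero Euler characteristic, by extending the almost stability theorem of Dicks and Dunwoody \cite{dd} to certain infinite stabilizers. The most general result so far is that of Margolis \cite{margolis}, who dispenses with duality and smallness but assumes that {\em both} $K$ and $G$ are virtually of type $\fp$. Here we remove every finiteness condition on $G$:

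\begin{quote}
{\em If $K$ is a near-normal subgroup of type $\fp$ in any group $G$, and $\cd G\le\cd K+1$, then $G$ acts on a tree whose vertex and edge stabilizers are all commensurable with $K$.}
\end{quote}

The full statement is Theorem C below, which allows other coefficient rings and virtual or Gorenstein dimension. For finitely generated $G$, type $\fp$ now becomes a conclusion. For $K=1$ we recover the theorem of Stallings, Swan and Dunwoody for groups of all cardinalities. The hypothesis on $K$ is sharp, in that type $\fp_{n-1}$ does not suffice when $\cd K=n$.

There are two obstacles. The first is cohomological: a corner argument in the spectral sequence of \cite{k06} is not available when $K$ is not a duality group and nothing is known about the dimension of the `quotient'. We show that with free coefficients over a field the spectral sequence always splits. This is an algebraic counterpart of the K\"unneth theorem for coarse bundles in \cite{margolis}, and it needs no hypothesis on $G$. The second obstacle is combinatorial. To pass from finitely generated subgroups to the whole group, Dicks and Dunwoody use an induction involving the orders of edge stabilizers, and a commensurability class of infinite groups need not carry any invariant measure of size. We count instead the cosets on which an almost invariant function fails to be constant.

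It is convenient to work in the following setting.

\begin{definition}
A non-empty family $\cS$ of subgroups of $G$ is {\em commensurate} if it is closed under conjugation and finite intersections, any two of its members are commensurable, and it contains every subgroup in which one of its members has finite index. A subgroup of $G$ is then called {\em open} if it contains a member of $\cS$. A subset of $G$ is called {\em bounded} if it is covered by finitely many cosets of a member of $\cS$.
\end{definition}

Boundedness depends neither on the member used nor on whether the cosets are left or right. Finite unions, products and inverses of bounded sets are bounded, and a bounded set meets only finitely many cosets of any open subgroup. An open subgroup is bounded if and only if it belongs to $\cS$. We say that a group is {\em finitely generated over} a subgroup $L$ if it is generated by $L$ together with a finite set. Two examples explain the terminology and the scope of the results.

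\begin{itemize}
\item
The subgroups commensurable with a near-normal subgroup $K$ form a commensurate family. The case $K=\Z$, $G=\Q$ is instructive: $G$ has dimension $2$ and does not split over a cyclic subgroup, but it is the fundamental group of a ray of infinite cyclic groups.
\item
The compact open subgroups of a totally disconnected locally compact group form a commensurate family. Here `open' has its usual meaning and `bounded' means relatively compact.
\end{itemize}

The spectral sequence is split in \S1, and in \S2 we use this to construct an almost invariant function. After preliminaries on cuts in \S3, we turn such a function into a tree in \S4. The decomposition theorem is deduced in \S5. In \S6 we apply \S4 to the second example and prove the Stallings--Swan--Dunwoody theorem for all totally disconnected locally compact groups, a problem recorded as open in \cite[Remark 5.7]{cmn}.

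\section{Splitting the spectral sequence}

In this section and the next, $k$ is a field, modules are left modules, and $\cS$ is a commensurate family in $G$. We use the construction of \cite[\S1]{k06} with $k$ in place of $\Z$. For a $kG$-module $M$ put $H^0(\cS,M)=\bigcup_{H\in\cS}M^H$. The modules with $M=H^0(\cS,M)$ form an abelian category $\Mod kG/\cS$. The functor $H^0(\cS,-)$ is right adjoint to the inclusion of this category, so it preserves injectives, and the category has enough injectives. The derived functors of the $G$-fixed point functor on $\Mod kG/\cS$ are written $H^p(G/\cS,-)$, and Kropholler's spectral sequence is
$$H^p(G/\cS,H^q(\cS,M))\implies H^{p+q}(G,M).$$
For an open subgroup $L$ we define $H^p(L/\cS,-)$ using the members of $\cS$ which lie in $L$. Restriction to $L$ has an exact left adjoint, namely induction, and so it preserves injectives. Hence for $M$ in $\Mod kG/\cS$ we can compute $H^p(L/\cS,M)$ from the $L$-fixed points of an injective resolution in that category. In particular there are restriction maps.

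For any set $W$ we let $G$ act on the functions $f:G\to W$ by
$$(gf)(x)=f(xg).$$

\begin{definition}
For a vector space $W$, let $\cF(W)$ be the module of finitely supported functions $G\to W$, and let $\cB(W)$ be the module of functions $G\to W$ with bounded support and open stabilizer.
\end{definition}

Up to isomorphism, the modules $\cF(W)$ are exactly the free $kG$-modules. The module $\cB(W)$ lies in $\Mod kG/\cS$. Each of its elements takes only finitely many values, so $\cB$ is an additive functor which commutes with direct sums.

\begin{theoremA}
Let $K\in\cS$ be of type $\fp_\infty$ over $k$, and write $D^q$ for the vector space $H^q(K,kK)$. For each vector space $W$ there are isomorphisms
$$H^m(L,\cF(W))\iso\bigoplus_{p+q=m}H^p\big(L/\cS,\cB(D^q\otimes W)\big),$$
defined for all open subgroups $L$ and compatible with restriction.
\end{theoremA}

\begin{proof}
Let $P_*$ be a free resolution of $k$ over $kG$. The modules $\Hom_k(P_q,\cF(W))$, with the conjugation action, are coinduced and hence injective. Therefore
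$$C^*=H^0\big(\cS,\Hom_k(P_*,\cF(W))\big)$$
is a complex of injectives in $\Mod kG/\cS$. For open $L$ the complex $(C^*)^L$ is $\Hom_{kL}(P_*,\cF(W))$, which computes $H^*(L,\cF(W))$. We shall compare $C^*$ with a complex that visibly splits.

\begin{itemize}
\item[Step 1.] A complex of vector spaces.
\end{itemize}
Let $Y^q$ consist of the linear maps $\lambda:P_q\to W$ such that, for each $p\in P_q$, we have $\lambda(hp)=0$ for all but finitely many $h\in K$. This defines a subcomplex $Y^*$ of $\Hom_k(P_*,W)$. It is unchanged if $K$ is replaced by another member of $\cS$. Indeed, if $H'=\bigcup_iHt_i$ is a finite union, then the condition for $H$ applied to the elements $t_ip$ gives the condition for $H'$ applied to $p$.

\begin{itemize}
\item[Step 2.] A quasi-isomorphism $\Theta:\cB(Y^*)\to C^*$.
\end{itemize}
For $b\in\cB(Y^q)$, $p\in P_q$ and $x\in G$ put
$$\Theta(b)(p)(x)=b(x)(xp).$$
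This formula commutes with the differentials. It also commutes with $G$, since both $\Theta(gb)(p)(x)$ and $(g\Theta(b))(p)(x)$ are equal to $b(xg)(xp)$.

Fix $H\in\cS$ and a coset $xH$, and let $\cF_{xH}$ be the $H$-submodule of $\cF(W)$ consisting of the functions supported on $xH$. The $H$-fixed elements of $\cB(Y^*)$ supported on $xH$ form a copy of $Y^*$, on which $\Theta$ is the map
$$\lambda\mapsto c,\qquad c(p)(xh)=\lambda(xhp)=\lambda\big((xhx^{-1})xp\big)\quad(h\in H).$$
By Step 1 for $xHx^{-1}$, this is an isomorphism of $Y^*$ onto $\Hom_{kH}(P_*,\cF_{xH})$, with inverse given by $\lambda(p)=c(x^{-1}p)(x)$. So $\Theta$ does take values in $C^*$, and on $H$-fixed points it is the natural map
$$\bigoplus_{xH}\Hom_{kH}(P_*,\cF_{xH})\to\Hom_{kH}\Big(P_*,\bigoplus_{xH}\cF_{xH}\Big).$$
This is a quasi-isomorphism, because $H$ is of type $\fp_\infty$ and so its cohomology commutes with direct sums. Both $\cB(Y^*)$ and $C^*$ are the directed unions of their $H$-fixed subcomplexes, so $\Theta$ is a quasi-isomorphism. The case $xH=K$ also shows that $H^q(Y^*)\iso H^q(K,kK\otimes W)\iso D^q\otimes W$.

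\begin{itemize}
\item[Step 3.] The splitting.
\end{itemize}
A complex of vector spaces is homotopy equivalent to its cohomology with zero differential, and $\cB$ preserves homotopy equivalences. Let $I_q^*$ be an injective resolution of $\cB(D^q\otimes W)$ in $\Mod kG/\cS$. Then $\bigoplus_qI_q^*[-q]$ and $C^*$ are bounded below complexes of injectives which are quasi-isomorphic, and so they are homotopy equivalent. Now take $L$-fixed points and pass to cohomology.
\end{proof}

\begin{corollaryA}
With $K$ as in Theorem A,
\begin{enumerate}
\item the spectral sequence degenerates at $E_2$ whenever $M$ is free;
\item if $\cd_kG$ is finite then
$$\cd_kG=\cd_kK+\max\{p:\ H^p(G/\cS,\cB(W))\ne0\text{ for some }W\}.$$
\end{enumerate}
\end{corollaryA}

\begin{proof}
The spectral sequence is the hypercohomology spectral sequence of $C^*$, so (1) follows from Step 3. For (2), recall that a finite cohomological dimension is the top degree in which cohomology with some free coefficient module is non-zero. In particular $\cd_kK$ is the largest $q$ with $D^q\ne0$. Since $\cB(W)$ is a direct summand of $\cB(D^q\otimes W)$ whenever $D^q\ne0$, the formula follows from Theorem A.
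\end{proof}

\section{Almost invariant functions}

\begin{definition}\label{def:proper}
A function $f$ from $G$ to a set is {\em almost invariant} if its stabilizer is open and, for every $g\in G$, the set
$$\Delta_g=\{x\in G:\ f(xg)\ne f(x)\}$$
is bounded. We call $f$ {\em proper} if, in addition, every open subgroup which fixes a function agreeing with $f$ outside a bounded set belongs to $\cS$.
\end{definition}

These functions arise from first cohomology in the classical way.

\begin{lemma}\label{lem:class}
Suppose that some class in $H^1(G/\cS,\cB(W))$ has non-zero restriction to every open subgroup which is not in $\cS$. Then $G$ has a proper almost invariant function.
\end{lemma}

\begin{proof}
The group $H^1(L/\cS,M)$ classifies extensions of $k$ by $M$ in $\Mod kL/\cS$. It is therefore the group of derivations $L\to M$ which vanish on some member of $\cS$, modulo inner derivations. Let $d$ be a derivation representing the given class and put $f(x)=d(x)(1)$. Evaluating $d(xg)=d(x)+xd(g)$ at $1$ gives $gf-f=d(g)$, so $f$ is almost invariant. Suppose that an open subgroup $L$ fixes a function $f'$ which agrees with $f$ outside a bounded set. Then $b=f-f'$ lies in $\cB(W)$ and $d(g)=gb-b$ for $g\in L$. The class thus restricts to zero on $L$, and so $L\in\cS$.
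\end{proof}

To treat dimension and virtual dimension at the same time, we shall assume only that the trivial module $k$ embeds in a module of projective dimension at most $m$. Such modules are called {\em characteristic}. The condition holds if $G$ has Gorenstein cohomological dimension at most $m$ over $k$ (see \cite{et,sterg}), but our proofs do not use this fact.

\begin{lemma}\label{lem:universal}
Let $\iota:k\to A$ be an embedding in a $kG$-module of projective dimension at most $m$. Then there are a free $kG$-module $F$ and a class $u\in H^m(G,F)$ such that the following hold for every subgroup $L$.
\begin{enumerate}
\item $H^j(L,P)=0$ for all free $kG$-modules $P$ and all $j>m$. If $u$ restricts to zero on $L$ then the same is true for $j=m$.
\item $H^j(L,P)\ne0$ for some $j$ and some free $kG$-module $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a projective resolution $Q_m\to\dots\to Q_0$ of $A$ and embed $Q_m$ as a direct summand in a free module $F$. The embedding represents a class $\widetilde u\in\Ext^m_{kG}(A,F)$, and we put $u=\iota^*\widetilde u$. Every $L$-map $Q_m\to P$ extends to $F$. Hence every element of $\Ext^m_{kL}(A,P)$ is the image of the restriction of $\widetilde u$ under an $L$-map $F\to P$.

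For (1) it is now enough to show that $\iota^*:\Ext^j_{kL}(A,P)\to H^j(L,P)$ is onto. The map $\iota\otimes1:P\to A\otimes P$ has free cokernel, so it has a retraction $\rho$. Tensoring a class $c\in\Ext^j_{kL}(k,P)$ with $A$ gives a class $A\otimes c\in\Ext^j_{kL}(A,A\otimes P)$, and
$$\iota^*\rho_*(A\otimes c)=\rho_*(\iota\otimes1)_*c=c.$$
If (2) were false then $H^*(L,-)$ would vanish on all $kG$-modules of finite projective dimension, whereas $H^0(L,A)\ne0$.
\end{proof}

\begin{proposition}\label{prop:function}
Let $K\in\cS$ be of type $\fp_\infty$ over $k$, with $H^n(K,kK)\ne0$. Suppose that $k$ embeds in a $kG$-module of projective dimension at most $n+1$. Then $G$ has a proper almost invariant function.
\end{proposition}

\begin{proof}
If $G\in\cS$ then a constant function will do, so assume that $G\notin\cS$. Let $u\in H^{n+1}(G,\cF(W_0))$ be the class given by Lemma \ref{lem:universal} with $m=n+1$, and let $L$ be any open subgroup which is not in $\cS$.

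The cosets of $L$ are unbounded, so $H^0(L/\cS,\cB(W))=0$ for every $W$. Since $D^n\ne0$, Theorem A shows that
\begin{equation}\label{eq:summand}
H^p(L/\cS,\cB(W))\text{ is a direct summand of }H^{n+p}(L,\cF(W)).
\end{equation}
By Lemma \ref{lem:universal}(1) it follows that $H^p(L/\cS,\cB(W))=0$ for all $p\ge2$ and all $W$. Theorem A therefore reduces to
\begin{equation}\label{eq:column}
H^j(L,\cF(W))\iso H^1\big(L/\cS,\cB(D^{j-1}\otimes W)\big).
\end{equation}
By Lemma \ref{lem:universal}(2), one of these groups is non-zero. So $H^1(L/\cS,\cB(W'))\ne0$ for some $W'$, and then $H^{n+1}(L,\cF(W'))\ne0$ by (\ref{eq:summand}). Lemma \ref{lem:universal}(1) now tells us that $u$ has non-zero restriction to $L$.

The isomorphisms (\ref{eq:column}) are compatible with restriction. Hence $u$ corresponds to a class in $H^1(G/\cS,\cB(D^n\otimes W_0))$ to which Lemma \ref{lem:class} applies.
\end{proof}

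\section{Cuts and trees}

Throughout this section $N$ is an open subgroup of $G$. Graphs may have loops and multiple edges, and actions preserve an orientation of the edges.

\begin{definition}
An {\em $\cS$-graph} for $N$ is a connected graph on which $N$ acts with all edge stabilizers in $\cS$. It is {\em cofinite} if there are finitely many orbits of edges. An {\em $\cS$-tree} is an $\cS$-graph which is a tree.
\end{definition}

Two observations about an $\cS$-graph will be used repeatedly. A bounded subset of $N$ carries a given edge to only finitely many edges. Conversely, the set of elements which carry a given edge into a given finite set is bounded. In particular, a member of $\cS$ contained in $N$ has finite orbits on any $\cS$-tree for $N$, and so it fixes a vertex.

Suppose that $N$ is generated by an open subgroup $L$ and a finite set $X$. Choose $U\in\cS$ contained in $L$ and in $sLs^{-1}$ for each $s\in X$. We write $\Gamma(N,L)$ for the graph with vertex set $N/L$ and edge set $N/U\times X$, in which $(gU,s)$ joins $gL$ to $gsL$. This is a cofinite $\cS$-graph, though it need not be locally finite.

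For a set $A$ of vertices in a connected graph $\Gamma$, the {\em coboundary} $\delta A$ is the set of edges with exactly one end in $A$. We call $A$ a {\em cut} if $\delta A$ is finite, and then $|\delta A|$ is its {\em size}. A cut is {\em tight} if both it and its complement span non-empty connected subgraphs; its coboundary then contains no smaller non-empty coboundary. A set of cuts is {\em nested} if, for any two members $A$ and $A'$, one of the four sets $A\cap A'$, $A\setminus A'$, $A'\setminus A$, $V\Gamma\setminus(A\cup A')$ is empty. We shall need the following result \cite[Theorem II.2.20 and Remark II.2.21]{dd}.

\begin{theorem}[Dicks and Dunwoody]\label{thm:dd}
Let $N$ act on a connected graph $\Gamma$. There is a chain $\cE_1\subseteq\cE_2\subseteq\cdots$ of $N$-invariant nested sets of tight cuts, each closed under complementation, such that the members of $\cE_r$ have size at most $r$ and every cut of size at most $r$ is a finite Boolean combination of members of $\cE_r$.
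\end{theorem}

A given edge lies in the coboundary of only finitely many tight cuts of size at most $r$ \cite[Proposition 4.1]{tw}, so only finitely many members of $\cE_r$ separate two given vertices. Dunwoody's construction (\cite[II.1.5]{dd}, or \cite[\S4]{dicks}) therefore provides an $N$-tree $T_r$ with edge set $\cE_r$ and an equivariant map $\pi:V\Gamma\to VT_r$, such that each $A\in\cE_r$ is the preimage of one of the two half-trees determined by the edge $A$. Note that two vertices which are separated by a cut of size at most $r$ have different images under $\pi$.

By the {\em cycle space} of $\Gamma$ we mean the kernel of the boundary map $\F_2E\Gamma\to\F_2V\Gamma$. The second part of the next lemma is Hamann's form \cite{hamann} of Dunwoody's accessibility theorem \cite{dunwoody85}. We include a version of Hamann's argument, to cover the graphs and actions needed here.

\begin{lemma}\label{lem:access}
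Let $\Gamma$ be a cofinite $\cS$-graph for $N$.
\begin{enumerate}
\item Each $T_r$ is a cofinite $\cS$-tree.
\item If the cycle space of $\Gamma$ is finitely generated as an $\F_2N$-module, then the chain $(\cE_r)$ is eventually constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stabilizer of $A\in\cE_r$ permutes the finite non-empty set $\delta A$ and contains the intersection of the stabilizers of its edges. So it belongs to $\cS$. Every orbit in $\cE_r$ has a member whose coboundary contains one of a fixed finite set of edges, and there are only finitely many such members.

(2) Let $z_1,\dots,z_m$ be generators, regarded as finite sets of edges, and let $\cZ$ be the set of all their translates. For $z\in\cZ$ write $Vz$ for the set of ends of edges of $z$. It suffices to bound the number of orbits in $\cE_r$ independently of $r$.

Let $A\in\cE_r$. If $z\in\cZ$ meets $\delta A$, then the members of $\cE_r$ which have the same intersection with $Vz$ as $A$ form a finite chain, by nestedness. Call $A$ {\em extreme} if it is the largest member of this chain for some such $z$. There are at most $\sum_i2^{|Vz_i|}$ orbits of extreme cuts.

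Suppose that $A$ is not extreme and that $\delta A$ meets some member of $\cZ$. For each $z\in\cZ$ which meets $\delta A$, let $A_z$ be the successor of $A$ in the corresponding chain. Then $A_z$ is minimal among the members of $\cE_r$ which strictly contain $A$. Two distinct cuts $A_z$ intersect and are incomparable, so their union is $V\Gamma$. Let $A'$ be one of the $A_z$ and put $\Sigma=\delta A\cap\delta A'$. If $A_z=A'$ then $z\cap\Sigma=z\cap\delta A$, which is non-empty and of even cardinality. If $A_z\ne A'$ then each edge of $z\cap\delta A$ has one end in $A$ and the other outside $A_z$, so both its ends lie in $A'$, and $z\cap\Sigma=\emptyset$. Thus $\Sigma$ is non-empty and meets every cycle in an even number of edges, so it is a coboundary. Tightness gives $\delta A=\Sigma=\delta A'$, which is impossible because $\emptyset\ne A\subsetneq A'$.

So if $A$ is not extreme, no edge of $\delta A$ lies on a cycle, and by tightness $\delta A$ is a single edge. The number of orbits of such cuts is at most twice the number of orbits of edges of $\Gamma$.
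\end{proof}

We need two standard facts from Bass--Serre theory \cite{serre}. The first is the process of {\em blowing up} a vertex. Let $T$ be an $\cS$-tree for $N$, let $t$ be a vertex, and let $T'$ be an $\cS$-tree for the stabilizer $N_t$. Replace the orbit $Nt$ by the forest $N\times_{N_t}T'$. Attach each edge formerly incident with $t$ to a vertex of $T'$ fixed by its stabilizer, making the choices on orbit representatives and extending equivariantly. The result is an $\cS$-tree for $N$, which is cofinite if $T$ and $T'$ are. It contains $T'$ as an $N_t$-subtree, the vertices of $T'$ have the same stabilizers in $N$ as in $N_t$, and the vertices of $T$ outside $Nt$ keep their stabilizers. The second fact is this.

\begin{lemma}\label{lem:fg}
Let $N$ be finitely generated over an open subgroup $L$, and let $T$ be a cofinite $\cS$-tree for $N$ in which $L$ fixes a vertex $t_0$. Then $N_{t_0}$ is finitely generated over $L$, and the stabilizer of each vertex outside $Nt_0$ is finitely generated over a member of $\cS$.
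\end{lemma}

\begin{proof}
Write $N$ as the fundamental group of the finite quotient graph of groups, with $N_{t_0}$ as one of the vertex groups. Express each of the finitely many generators of $N$ over $L$ as a word in stable letters and elements of vertex groups. Shrink each vertex group to the subgroup generated by those of its elements which occur in these words, by the incident edge groups and, in the case of $N_{t_0}$, by $L$. The fundamental group of the new graph of groups maps onto $N$. By the normal form theorem its image meets each old vertex group in the new one, so no vertex group has in fact changed. It remains only to note that each edge group is finitely generated over its intersection with any given open subgroup.
\end{proof}

\section{An almost stability theorem}

\begin{theoremB}
Let $\cS$ be a commensurate family in a group $G$, and suppose that $G$ has a proper almost invariant function. Then $G$ acts on a tree with all vertex and edge stabilizers in $\cS$. If $G$ is finitely generated over a member of $\cS$, then the tree can be chosen cofinite.
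\end{theoremB}

When $\cS$ is the family of finite subgroups, this is a consequence of the almost stability theorem \cite[III.8.5]{dd}. The overall plan of a transfinite induction, and the restriction of functions in Lemma \ref{lem:separate}, are modelled on the proof of that theorem; see also \cite{dicks}. We treat only proper functions, and make no claim about the analogue of the almost stability theorem without properness.

For the rest of the section we fix a proper almost invariant function $f$ and a subgroup $K\in\cS$ which fixes $f$. The sets $\Delta_g$ are as in Definition \ref{def:proper}.

\begin{definition}
Let $L$ be an open subgroup. A coset $xL$, with $x\in G$, is {\em active} if $f$ is not constant on it. We write $a(L)$ for the number of active cosets of $L$.
\end{definition}

If $N$ is generated by $L$ and a finite set $X$, then every active coset of $N$ either contains an active coset of $L$ or meets the bounded set $\bigcup_{s\in X}\Delta_s$. Hence $a(N)$ is finite whenever $a(L)$ is. In particular $a(N)$ is finite if $N$ is finitely generated over a member of $\cS$, for then $N$ is finitely generated over $N\cap K$, and $a(N\cap K)=0$.

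Suppose further that $f$ is constant on each coset of $L$ inside $xN$. Then
$$f_x(gL)=f(xg)\qquad(g\in N)$$
defines a function on the vertices of $\Gamma(N,L)$. It changes across the edge $(gU,s)$ only if $g\in x^{-1}\Delta_s$, and so across only finitely many edges. Therefore $f_x$ has finitely many level sets, and they are cuts.

\begin{lemma}\label{lem:absolute}
If $N$ is finitely generated over a member of $\cS$, then $N$ has a cofinite $\cS$-tree whose vertex stabilizers all belong to $\cS$.
\end{lemma}

\begin{proof}
Put $L=N\cap K$, so that $f_x$ is defined on $\Gamma=\Gamma(N,L)$ for every $x\in G$. It is constant unless $xN$ is active, and $f_{xg}$ is a translate of $f_x$ for $g\in N$. Since $a(N)$ is finite, there is a bound $r$ on the sizes of the level sets of all the $f_x$. Let $T=T_r$ and let $t_0$ be the image under $\pi$ of the vertex $L$.

Let $P$ be the stabilizer of a vertex $t$ of $T$, and suppose that $P\notin\cS$. If $e$ is an edge of $T$ and $p\in P$, then $pt_0$ is on the same side of $e$ as $t$ unless $p^{-1}e$ lies on the path $[t,t_0]$. This exception occurs only for a bounded set of $p$. So for $A\in\cE_r$, the set $\{p\in P:\ pL\in A\}$ is either bounded or has bounded complement in $P$. This property passes to Boolean combinations, and hence to the level sets of each $f_x$. These level sets are finite in number and $P$ is unbounded. It follows that on each coset $xP$ the function $f$ takes a single value outside a bounded set.

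Let $f'$ be the function which is constant on each $xP$ with this value. Then $P$ fixes $f'$. By Lemma \ref{lem:fg}, $P$ is finitely generated over a member of $\cS$, so it has only finitely many active cosets. Hence $f'$ agrees with $f$ outside a bounded set, contrary to properness.
\end{proof}

\begin{definition}
An open subgroup $L$ of $N$ is a {\em factor} of $N$ if there is a cofinite $\cS$-tree for $N$ with a vertex $t$ such that $N_t=L$ and all vertices outside $Nt$ have stabilizers in $\cS$.
\end{definition}

\begin{lemma}\label{lem:factor}
In the situation of Lemma \ref{lem:fg}, $N_{t_0}$ is a factor of $N$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:absolute} applies to the stabilizers of the vertices outside $Nt_0$. Blow up each of these finitely many orbits using the tree which it provides.
\end{proof}

\begin{lemma}\label{lem:separate}
Let $L$ be open with $a(L)$ finite, and let $N$ be finitely generated over $L$. If no coset of $N$ contains two active cosets of $L$, then $L$ is a factor of $N$.
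\end{lemma}

\begin{proof}
Let $B$ be the union of the active cosets of $L$. For $g\in N$ define a function $\phi(g)$ on $G$ by
$$\phi(g)(x)=\begin{cases}f(xg)&\text{if }x\in B,\\ f(x)&\text{if }x\notin B.\end{cases}$$
It has the following properties.
\begin{enumerate}
\item[(a)] $\ell\phi(g)=\phi(\ell g)$ for $\ell\in L$. This holds because $BL=B$ and $f(x\ell)=f(x)$ for $x\notin B$.
\item[(b)] The stabilizer of $\phi(g)$ belongs to $\cS$. Indeed it contains $L\cap gKg^{-1}$ by (a), and $\phi(g)$ agrees with $f$ outside $\Delta_g$, so properness applies.
\item[(c)] $\phi(g\ell)=\phi(g)$ for $g\in N\setminus L$ and $\ell\in L$. For if $x\in B$, then $xL$ and $xgL$ are distinct cosets inside $xN$, so $xgL$ is not active.
\end{enumerate}
By (c) we can define a function $\psi$ on the vertices of $\Gamma=\Gamma(N,L)$ by putting $\psi(gL)=\phi(g)$ for $g\notin L$ and $\psi(L)=*$, where $*$ is a new symbol fixed by $L$. By (a), $\psi$ is $L$-equivariant.

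If $\psi$ changes across the edge $(gU,s)$, then $g$ lies in $L\cup Ls^{-1}\cup B^{-1}\Delta_s$. Since $a(L)$ is finite, this set is contained in $LC$ for some bounded set $C$. So the edges across which $\psi$ changes lie in finitely many $L$-orbits, with representatives $e_1,\dots,e_m$ say.

Let $w\ne*$ be a value of $\psi$ and put $A_w=\psi^{-1}(w)$. An edge of $\delta A_w$ has the form $\ell e_i$, where $\ell\psi(y)=w$ for some end $y$ of $e_i$. By (b), the elements $\ell\in L$ for which this happens form a bounded set. Hence $A_w$ is a cut. Moreover $\delta A_w\ne\emptyset$, because $A_w$ omits the vertex $L$, and so $w$ lies in the $L$-orbit of one of the finitely many values $\psi(y)$. As $A_{\ell w}=\ell A_w$, there is a bound $r$ on the sizes of all the $A_w$.

Every vertex of $\Gamma$ other than $L$ is thus separated from $L$ by a cut of size at most $r$. So the image of the vertex $L$ in $T_r$ has stabilizer exactly $L$, and Lemma \ref{lem:factor} completes the proof.
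\end{proof}

We come to the key step. Let us call an open subgroup $L$ {\em settled} if $a(L)$ is finite and $a(L)\le a(N)$ for every subgroup $N$ which is finitely generated over $L$.

\begin{proposition}\label{prop:settled}
Let $L$ be a settled subgroup which is finitely generated over an open subgroup $H$ with $a(H)\le1$. Then $L$ is a factor of every subgroup $M$ which is finitely generated over $L$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:separate}, $H$ is a factor of $M$. Let $T$ be the corresponding tree and let $t_0$ be its vertex with stabilizer $H$. Form a graph $\Gamma$ from $T$ by identifying $gt_0$ with $g\ell t_0$ for all $g\in M$ and $\ell\in L$, leaving the edge set unchanged. Then $\Gamma$ is a cofinite $\cS$-graph for $M$. The image $v$ of $t_0$ has stabilizer $L$, and the vertices outside $Mv$ have stabilizers in $\cS$.

\begin{itemize}
\item[{\bf Claim 1.}] The cycle space of $\Gamma$ is finitely generated over $\F_2M$.
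\end{itemize}
The boundary map of $T$ carries the cycle space of $\Gamma$ isomorphically onto the kernel of $\F_2VT\to\F_2V\Gamma$. If $L$ is generated by $H$ and a finite set $X$, then this kernel is generated by the elements $t_0+st_0$ with $s\in X$. This proves the claim.

By Lemma \ref{lem:access} there are a cofinite $\cS$-tree $T'$ for $M$ and an equivariant map $\pi:V\Gamma\to VT'$ such that vertices separated by any cut of $\Gamma$ have different images. Let $N$ be the stabilizer of $\pi(v)$. By Lemmas \ref{lem:fg} and \ref{lem:factor}, $N$ is finitely generated over $L$ and is a factor of $M$. We shall prove that $N=L$.

\begin{itemize}
\item[{\bf Claim 2.}] In any $\cS$-tree for $N$, a vertex fixed by $L$ is fixed by $N$.
\end{itemize}
Let $t$ be a vertex fixed by $L$ in such a tree. Use this tree to blow up $T'$ at $\pi(v)$, obtaining an $\cS$-tree $T''$ for $M$ which has $t$ as a vertex. The stabilizers of the vertices of $\Gamma$ outside $Mv$ fix vertices of $T''$, so there is an equivariant map $\rho:V\Gamma\to VT''$ with $\rho(v)=t$.

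The preimage under $\rho$ of a half-tree is a cut. To see this, let $e$ be the edge defining the half-tree and let $\epsilon$ be an edge of $\Gamma$ with ends $y$ and $y'$. Then $g\epsilon$ lies in the coboundary only if $g^{-1}e$ lies on the path $[\rho(y),\rho(y')]$. This confines $g$ to a bounded set, and $\Gamma$ is cofinite. Consequently, if $g\in N$ and $gt\ne t$, then some cut of $\Gamma$ separates $v$ from $gv$. This contradicts $\pi(gv)=\pi(v)$.

\begin{itemize}
\item[{\bf Claim 3.}] Every active coset of $N$ contains an active coset of $L$.
\end{itemize}
Suppose that $xN$ is a counterexample. Then $f_x$ is a well defined non-constant function on the vertices of $\Gamma(N,L)$. One of its level sets is a cut which separates the vertex $L$ from some vertex $gL$ with $g\in N$. In a suitable tree $T_r$ for $\Gamma(N,L)$, the image of the vertex $L$ is then fixed by $L$ but not by $g$, contrary to Claim 2.

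By Claim 3, the map $xL\mapsto xN$ from active cosets of $L$ to active cosets of $N$ is surjective. Since $L$ is settled, $a(L)\le a(N)$ and $a(L)$ is finite, so the map is injective as well. Lemma \ref{lem:separate} now shows that $L$ is the stabilizer of a vertex in an $\cS$-tree for $N$, and Claim 2 gives $N=L$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The last assertion is Lemma \ref{lem:absolute}. For the general case, enumerate $G$ as $\{g_\alpha:\ \alpha<\kappa\}$, where $\kappa$ is an ordinal. We construct an ascending chain of settled subgroups $N_\alpha$, for $\alpha\le\kappa$, starting from $N_0=K$.

Given $N_\alpha$, consider the subgroups which are finitely generated over $N_\alpha$ and contain $g_\alpha$ and all the active cosets of $N_\alpha$. There are such subgroups, because $a(N_\alpha)$ is finite. Let $N_{\alpha+1}$ be one for which $a$ takes its least value. Any subgroup finitely generated over $N_{\alpha+1}$ was among those considered, so $N_{\alpha+1}$ is settled.

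For a limit ordinal $\lambda$ put $N_\lambda=\bigcup_{\alpha<\lambda}N_\alpha$. Suppose that $f(xg)\ne f(x)$ with $g\in N_\lambda$. Then $g\in N_\alpha$ for some $\alpha<\lambda$, so $xN_\alpha$ is active and $x\in N_{\alpha+1}$. Thus the only coset of $N_\lambda$ which can be active is $N_\lambda$ itself, and $a(N_\lambda)\le1$. It follows that $N_\lambda$ is settled, since a coset which contains an active coset is active.

We have $N_\kappa=G$. Each $N_\alpha$ is finitely generated over some $N_\lambda$ with $\lambda$ either zero or a limit, and then $a(N_\lambda)\le1$. By Proposition \ref{prop:settled}, $N_\alpha$ is a factor of $N_{\alpha+1}$ for every $\alpha<\kappa$.

Finally we construct $N_\alpha$-trees $T^\alpha$ with all stabilizers in $\cS$, in such a way that for $\alpha<\beta$ the tree $T^\alpha$ is an $N_\alpha$-subtree of $T^\beta$ whose vertices have the same stabilizers in $N_\beta$ as in $N_\alpha$. Let $T^0$ be a point. To obtain $T^{\alpha+1}$, take a tree which exhibits $N_\alpha$ as a factor of $N_{\alpha+1}$ and blow up its distinguished vertex using $T^\alpha$. At limit ordinals take unions. The stated properties persist at both kinds of step, and $T^\kappa$ is the required tree.
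\end{proof}

\section{The Decomposition Theorem}

\begin{theoremC}
Let $K$ be a near-normal subgroup of a group $G$ and let $n\ge0$. Suppose that one of the following holds.
\begin{itemize}
\item[$(\alpha)$] For some non-zero commutative ring $R$, the group $K$ has a subgroup of finite index which is of type $\fp$ and dimension $n$ over $R$, and $G$ has a subgroup $G_0$ of finite index with $\cd_RG_0\le n+1$.
\item[$(\beta)$] For some field $k$, the group $K$ is of type $\fp_\infty$ over $k$ with $H^n(K,kK)\ne0$, and $k$ embeds in a $kG$-module of projective dimension at most $n+1$.
\end{itemize}
Then $G$ is the fundamental group of a graph of groups whose vertex and edge groups are all commensurable with $K$. If $G$ is finitely generated over $K$, then the graph can be chosen finite.
\end{theoremC}

\begin{proof}
Let $\cS$ be the family of all subgroups commensurable with $K$. In case $(\beta)$, Proposition \ref{prop:function} supplies a proper almost invariant function, and Theorem B supplies the tree.

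We reduce $(\alpha)$ to $(\beta)$ by passing to a field, as is done in \cite{margolis} for principal ideal domains. Replace $K$ by its given subgroup of finite index, and let $P_n\to\dots\to P_0$ be a resolution of $R$ by finitely generated projective $RK$-modules. The right $RK$-module $D=H^n(K,RK)$ is the cokernel of the map of duals $P_{n-1}^*\to P_n^*$, where $P_{-1}=0$. It is finitely generated. It is also non-zero, for otherwise $P_n\to P_{n-1}$ would be split injective and the resolution could be shortened. Hence $D$ has a simple quotient $\overline D$.

Let $k$ be the centre of the division ring of endomorphisms of $\overline D$. This is a field and an $R$-algebra, and $D\otimes_Rk$ maps onto $\overline D$. Projective resolutions of the trivial module split over $R$, so they remain resolutions after tensoring with $k$. Thus $K$ is of type $\fp$ over $k$, with
$$H^n(K,kK)\iso D\otimes_Rk\ne0,$$
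and $\cd_kG_0\le n+1$. The permutation module $k[G/G_0]$ therefore has projective dimension at most $n+1$, and the sum of the cosets spans a copy of $k$ in it.
\end{proof}

For cohomological dimension itself the theorem has a converse. When $K=1$ the resulting statement is Dunwoody's theorem \cite{dunwoody79}.

\begin{corollaryC}
Let $R$ be a non-zero commutative ring, and let $K$ be a near-normal subgroup of $G$ which is of type $\fp$ over $R$ with $\cd_RK=n$. Then the following are equivalent:
\begin{enumerate}
\item $\cd_RG\le n+1$;
\item the order of every finite subgroup of $G$ is invertible in $R$, and $G$ acts on a tree with all vertex and edge stabilizers commensurable with $K$.
\end{enumerate}
If these hold and $G$ is finitely generated, then $G$ is of type $\fp$ over $R$.
\end{corollaryC}

\begin{proof}
Finite subgroups of a group of finite dimension over $R$ have invertible order, so (1) implies (2) by Theorem C. Assume (2) and let $T$ be the tree. By Serre's theorem, dimension over $R$ is a commensurability invariant among groups whose finite subgroups have invertible order \cite[\S5]{bieri}. So every stabilizer has dimension $n$, and is of type $\fp$. The exact sequence
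$$0\to R[ET]\to R[VT]\to R\to0$$
gives (1). If $G$ is finitely generated then we may take $T$ cofinite, and the same sequence shows that $G$ is of type $\fp$.
\end{proof}

The next consequence was obtained in \cite{margolis} for finitely presented $G$ and $K$.

\begin{corollary}
Let $G$ be any group with $\cd_\Z G\le2$, and let $K$ be a non-trivial near-normal subgroup of type $\fp_2$ and infinite index. Then $K$ is free, and $G$ is the fundamental group of a graph of finitely generated free groups all commensurable with $K$.
\end{corollary}

\begin{proof}
The group $K$ is of type $\fp$ and has dimension $1$ or $2$. If the dimension were $2$, then the proof of Theorem C would give a field $k$ with $\cd_kK=\cd_kG=2$. By Corollary A some $\cB(W)$ would have a non-zero $G$-fixed point, so $G$ would be bounded, contrary to hypothesis. Thus $\cd_\Z K=1$ and Theorem C applies. The group $K$ and all the vertex and edge groups are finitely generated of dimension one, and so they are free \cite{stallings}.
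\end{proof}

\begin{remark}
Suppose that $K$ is normal in Theorem C. It has finite orbits on the tree, so its fixed points form a non-empty subtree, and $G/K$ acts on this with finite stabilizers. This shows that the finiteness condition on $K$ cannot be relaxed to type $\fp_{n-1}$ for any $n\ge1$. Let $E$ be the direct product of $n$ free groups of rank two, and let $K$ be the kernel of the homomorphism $E\to\Z$ which sends each free generator to $1$. This is the Stallings--Bieri group, which is of type $\fp_{n-1}$ but not $\fp_n$ \cite{bieri76}. It follows that $\cd_\Z K=n$. The group $G=E\times\Z$ has dimension $n+1$, but $G/K\iso\Z^2$ does not act on a tree with finite stabilizers.
\end{remark}

\section{An application to totally disconnected groups}

Let $G$ be a totally disconnected locally compact group and let $\cS$ be its family of compact open subgroups. Then $\Mod\Q G/\cS$ is the category of discrete $\Q G$-modules, and $H^*(G/\cS,-)$ is the rational discrete cohomology of Castellano and Weigel \cite{cw}. We write $\cd_\Q G$ for the associated dimension. By \cite[\S3]{cw}, the projective objects are the direct summands of direct sums of modules $\Q[G/U]$ with $U\in\cS$, and $\cd_\Q G\le1$ if and only if $\Q$ has a projective resolution of length at most one.

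The following theorem was proved for compactly presented groups by Castellano \cite{castellano}, and for compactly generated groups whose compact open subgroups have bounded Haar measure by Castellano, Marchionna and Weigel \cite{cmw}. The compactly generated case is also closely related to Margolis's theorem \cite{margolis2} that a quasi-geodesic space of coarse cohomological dimension one is a quasi-tree.

\begin{theoremD}
A totally disconnected locally compact group $G$ satisfies $\cd_\Q G\le1$ if and only if it acts on a tree with compact open vertex and edge stabilizers. If $G$ is compactly generated, then the tree can be chosen cofinite.
\end{theoremD}

\begin{proof}
The chain complex of such a tree is a projective resolution of $\Q$ of length at most one. Conversely, suppose that $\cd_\Q G\le1$. Fix $K\in\cS$ and let $I$ be the kernel of the augmentation $\Q[G/K]\to\Q$. Then $I$ is projective, by Schanuel's lemma.

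The module $\cB(\Q)$ consists of the locally constant, compactly supported functions on $G$. For $U\in\cS$, sending $gU$ to the characteristic function of $Ug^{-1}$ identifies $\Q[G/U]$ with the submodule of functions invariant under left translation by $U$. Averaging over left translation by $U$ is a $G$-equivariant retraction onto this submodule. Since $\cB$ commutes with direct sums, it follows that $I$ is a direct summand of some $\cB(W)$.

Consider the derivation $d:G\to I\subseteq\cB(W)$ given by $d(g)=gK-K$, which vanishes on $K$. Suppose that its restriction to an open subgroup $L$ is inner in $\cB(W)$. Projecting to $I$, we find $c\in I$ with $gK-K=gc-c$ for all $g\in L$. Then $K-c$ is a non-zero $L$-fixed element of $\Q[G/K]$. So $L$ has a finite orbit on $G/K$, and $L$ is compact. Lemma \ref{lem:class} now gives a proper almost invariant function, and Theorem B gives the tree. For the last statement, note that a compactly generated group is finitely generated over any compact open subgroup.
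\end{proof}

We finish with an affirmative answer to Question D of \cite{cmw}.

\begin{corollary}
If $\cd_\Q G\le1$, then every compactly generated closed subgroup of $G$ is compactly presented.
\end{corollary}

\begin{proof}
A closed subgroup acts on the tree of Theorem D with stabilizers which are compact and open in it, so it too has dimension at most one. If it is compactly generated, then by Theorem D it is the fundamental group of a finite graph of profinite groups, and such a group is compactly presented.
\end{proof}

\end{document}
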